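# The sine-Gordon and generalized parabolic Anderson models in infinite volume, in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the dynamical sine-Gordon model on $\mathbb R^2$, globally in time, for all $\beta^2<8\pi$ and all real couplings. With positive mass, its largest invariant measure satisfies all the Osterwalder–Schrader axioms and is non-Gaussian at nonzero coupling. At nonnegative coupling of any size, it is the only invariant measure and attracts every initial condition. We also prove global well-posedness of the generalized parabolic Anderson model on $\mathbb R^d$ throughout its subcritical regime.

## 1. Introduction

The generalized parabolic Anderson model is
$$(\partial_t-\Delta)u=\sum_iF_i(u)\xi_i,\qquad \xi_i\in C^{\alpha-2}.\tag{gPAM}$$
It is subcritical for $\alpha>0$. A main motivation for studying it is the stochastic quantization of the sine-Gordon field theory,
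$$(\partial_t-\Delta+m^2)\phi=-\lambda\,{:}\!\sin\beta\phi\!{:}+\sqrt2\,\zeta .\tag{SG}$$
Here $\zeta$ is white noise on $\mathbb R\times\mathbb R^2$, and the subcritical range is $\beta^2<8\pi$.

### Previous results

*Dynamics.* On the torus, (SG) is locally well posed for $\beta^2<8\pi$ [CHS]. Global bounds were obtained in partial ranges in [CFW, BC], and for both equations in the full range by Esquivel and Schwarzfischer [ES]. On the plane, Shen, Zhu and Zhu [SZZ] solved (gPAM) for $\alpha>3-\sqrt5$. They expected their method to extend to (SG) for $\beta^2<4\pi(\sqrt5-1)$. Bringmann and Cao [BC] note that in infinite volume even local existence is unclear in their regime.

*Measures.* In finite volume the sine-Gordon measure is known for all $\beta^2<8\pi$ and all couplings [P, BRV]; see also [DH]. Radu [R] proved a log-Sobolev inequality in this range, uniformly in the volume at small coupling. On the plane there are constructions for $\beta^2<4\pi$ [FP, GHOZ]. Gubinelli and Meyer [GM] reach $\beta^2<6\pi$, with the axioms and non-Gaussianity at small coupling. Meyer [M, §1.2] lists the construction on $\mathbb R^2$ for all $\beta^2<8\pi$ and $\lambda\in\mathbb R$ as open. We solve the massive case.

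### Results

Let $\mathcal X$ be the space of distributions with $\|\phi\|_\theta:=\|\langle x\rangle^{-\theta}\phi\|_{C^{-\theta}}<\infty$ for every $\theta>0$. It is Polish, and its bounded sets are relatively compact.

For $\varepsilon\in2^{-\mathbb N}$, identify functions on $\varepsilon\mathbb Z^2$ with functions constant on the cells $x+[0,\varepsilon)^2$. Data are discretized by cell averages. For $L\in\mathcal N:=\{5\cdot2^j:j\ge2\}$, let $\zeta^L$ be the spatially periodic extension of $\zeta$ from $[-L,L)^2$, and put $\zeta^\infty=\zeta$. The lattice equation is
$$\mathcal L\phi=-\lambda c_\varepsilon\sin\beta\phi+\sqrt2\,\zeta^L_\varepsilon,\qquad \mathcal L=\partial_t-\Delta_\varepsilon+m^2,\qquad c_\varepsilon=\varepsilon^{-\beta^2/4\pi}.\tag{1}$$
For $m>0$ and $L<\infty$, its reversible measure on periodic fields is the lattice sine-Gordon measure $\mu_{\varepsilon,L}$. This is the massive free field weighted by $\exp(\lambda c_\varepsilon\beta^{-1}\int\cos\beta\phi)$.

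**Theorem A.** Let $0<\beta^2<8\pi$, $\lambda\in\mathbb R$, $m\ge0$ and $\phi_0\in\mathcal X$. As $\varepsilon\to0$ and $L\to\infty$ in any manner, with $L=\infty$ allowed, the solution of (1) converges in probability in $C([0,T],\mathcal X)$ for every $T$. The limit defines an order-preserving Feller semigroup $\mathsf T_t$ on $\mathcal X$.

**Theorem B.** Suppose in addition that $m>0$.

1. For every $\lambda\in\mathbb R$, $\mathsf T_t$ has a largest invariant probability measure $\mu$ in the stochastic order. It is reversible, Euclidean invariant, reflection positive and mixing under translations. For each $\theta$ there are $C,c>0$ with $\mu(\|\phi\|_\theta>r)\le Ce^{-r^c}$. In particular, its moments satisfy all the axioms of [OS]. If $\lambda\ne0$, it is not Gaussian.
2. If $\lambda\ge0$, then $\mu$ is the only invariant probability measure, $\mathsf T_t(\phi_0,\cdot)\to\mu$ weakly for every $\phi_0\in\mathcal X$, and $\mu_{\varepsilon,L}\to\mu$.

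For (gPAM) we use the regularity structure of [H, §8], with finitely many noises. Fix $\alpha\in(0,1)$, taken irrational after an arbitrarily small decrease, and $\gamma\in(2-\alpha,2)$. For an admissible model, let $N(x)$ be one plus its norm on $[-2,T+2]\times B(x,10)$. Let $\|U\|_x$ be the $\mathcal D^{\gamma,0}$ norm on $(0,T]\times B(x,1)$.

**Theorem C.** There are $\theta_0,C_0>0$, depending on $d,\alpha,\gamma$, such that the following holds. Let $F_i\in C_b^\infty$ and $0<\theta\le\theta_0$, and suppose $N(x)+|u_0(x)|\lesssim\langle x\rangle^\theta$. Then (gPAM) has a solution on $[0,T]\times\mathbb R^d$ with $\|U\|_x\lesssim\langle x\rangle^{C_0\theta}$. It is unique among solutions with $\|U\|_x\lesssim\langle x\rangle^{C_0\theta_0}$.

By Borel–Cantelli, the hypothesis holds for any stationary random model whose local norm has all moments. An example is the BPHZ lift of spatial white noise on $\mathbb R^3$ [CH]. We require more derivatives of $F_i$ than [SZZ] does.

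Theorems A and B concern the lattice regularization, and we do not compare it with the mollification in [CHS]. We do not prove a mass gap or treat the massless equilibrium.

### Method

We expand the exact solution map over dyadic time intervals. The defect created at scale $h$ is quadratic in the effective coupling. Its propagation to larger scales costs only the growth rate of the linear term. This closes an induction for every $\beta^2<8\pi$.

The use of holomorphic solution maps is in the spirit of [K], and the martingale summation is in the spirit of [Lê]. The complex shift comes from [MS, DH], and the charge and parity cancellation is that of [CHS]. In infinite volume we combine the constant barriers of [ES] with exponential locality, as in [HL]. The uniqueness proof combines ordered couplings (compare [BS]) with Gaussian domination [FP], following the outline of [LM].

## 2. The ultraviolet problem

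Put
$$b=\frac{\beta^2}{8\pi},\quad a=1-b,\quad \kappa=a-\frac{ab}5,\quad \delta=\frac{ab}{1000},\quad k=\lceil12/\delta\rceil .$$
Then $\kappa<a-30\delta$, $2\kappa-30\delta\ge3a/2$ and $b+\kappa>a$. Constants never depend on $\varepsilon$ or $L$.

In this section $L<\infty$. Time intervals $J=[J^-,J^+]$ are dyadic, with length $h=|J|\in[\varepsilon^2,h_0]$, where $h_0$ is a sufficiently small constant. The halves of $J$ are $J_1,J_2$. *Negligible* means $O(h^q)$ for every $q$.

Lattice sums are written as integrals. We put $\partial^n=\partial_t^{n_0}\nabla_1^{n_1}\nabla_2^{n_2}$, with lattice differences, and $|n|=2n_0+n_1+n_2$. The norms below involve $n_0+n_1+n_2\le k$. Fix a smooth nonincreasing $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

### 2.1 Gaussian preliminaries

The kernel of $P_t=e^{t(\Delta_\varepsilon-m^2)}$ satisfies the standard bounds
$$|\partial^np_t(x)|\le C_ns^{-1-|n|/2}e^{-|x|/\sqrt s},\qquad s=t+\varepsilon^2,\quad t\le2.\tag{2}$$
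For $t>0$, $P_t$ composed with cell averaging converges in operator norm on $L^\infty(\mathbb R^2)$ as $\varepsilon\to0$. Define
$$K(t,x)=\sqrt2\,\mathbf 1_{t\ge0}\,\chi(t)\,\chi(|x|s^{2\delta-1/2})\,p_t(x),\qquad Z=K*\zeta^L_\varepsilon,\qquad \eta=\sqrt2\zeta_\varepsilon^L-\mathcal LZ .$$
By (2), the kernel of $\eta$ has compact support and, for small $\varepsilon$, uniformly bounded derivatives up to any fixed order.

The local central limit theorem gives $\|K(t)\|_{L^2}^2=(4\pi t)^{-1}+O(1+\varepsilon^2t^{-2})$ for $t\ge\varepsilon^2$. Consequently
$$\gamma_\varepsilon(t):=c_\varepsilon\exp\Big(-\frac{\beta^2}2\int_0^t\|K\|_{L^2}^2\Big)\le Ct^{-b},$$
and $\gamma_\varepsilon(t)$ converges as $\varepsilon\to0$.

Let $\mathcal F_u$ be the filtration of the noise. Let $Z_J$ and $Y_{u,J}$ be the contributions to $Z|_J$ of the noise in $J$ and in $[u,J^-]$, respectively. Write $Y_{I,J}=Y_{I^-,J}$ and $Y_J=Y_{-\infty,J}$. On $J$, put $s=t-J^-+\varepsilon^2$.

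By (2), $\operatorname{Var}\partial^nY_{u,J}\le Cs^{-|n|}\log(1/s)$. Gaussian supremum bounds therefore give
$$|\partial^nY_{u,J}|\le\tfrac1{10}s^{-4\delta-|n|/2}\quad\text{on }J\times B(y,2),\tag{3}$$
outside an event of probability $\exp(-h^{-7\delta})$. For $r\ge h$, a contribution of noise from before $J^--r$ similarly obeys the bound $h^{-4\delta}r^{-|n|/2}$.

As $\varepsilon\to0$, $Z$ converges in probability in $C([0,T],\mathcal X)$. The fields $\eta$ and $Y_J(t)$, for $t>J^-$, converge locally uniformly in probability.

### 2.2 The expansion

For a complex phase $\psi$ on $J\times\varepsilon\mathbb Z^2$ and complex $\lambda$, put $W_J[\psi]=w(J^+)$, where
$$\mathcal Lw=-\lambda c_\varepsilon\sin\beta(Z_J+\psi+w),\qquad w(J^-)=0,$$
provided a bounded solution exists. Phases need not be periodic. Define
$$|\psi|_J(y)=\sup_{t,n}s^{|n|/2}|\partial^n\psi(t,y)|,\qquad |\psi|_J=\sup_y|\psi|_J(y),$$
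$$[\varphi]_J=\sup_{t,y}s^{6\delta}\max\Big\{\operatorname*{osc}_{[t,J^+]\times B(y,1)}\varphi,\ \max_{n\ne0}s^{|n|/2}|\partial^n\varphi(t,y)|\Big\},$$
$$\|\psi\|_J=\max\{[\operatorname{Re}\psi]_J,\ |\operatorname{Im}\psi|_J\}\le|\psi|_J .$$
The seminorm $\|\cdot\|_J$ vanishes on real constants and decreases under restriction to subintervals. By (2), $|P_{\cdot-J^-}w|_J\le C\|w\|_\infty$. If (3) holds for all $y$, then $\|Y_{u,J}\|_J\le h^{2\delta}$.

Fix $\lambda_0$ larger than the modulus of the physical coupling. Let $\mathcal U_J$ be the set of $(\psi,\lambda)$ with
$$\max(\|\psi\|_J,|\lambda|/\lambda_0)<2-h^\delta .$$
Define $\mathcal U_J^+$ in the same way, with the radius halfway between $2-h^\delta$ and $2-(h/2)^\delta$. We usually suppress $\lambda$.

The gaps between these radii are of order $h^\delta$, so they accommodate perturbations of size $O(h^{2\delta})$. We repeatedly use Cauchy's estimate: a holomorphic function bounded by $M$ is $CMh^{-\delta}$-Lipschitz for $|\cdot|_J$ at distance $ch^\delta$ from the boundary.

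Call $J$ **ready** if $h=\varepsilon^2$, or if both halves are good and $\|Y_{J,J_2}\|_{J_2}\le h^{2\delta}$. Call $J$ **good** if it is ready and $\|W_J\|_\infty\le h^\kappa$ on $\mathcal U_J$. These recursively defined events depend only on the noise in $J$.

If $J$ is ready, then $W_J$ is holomorphic on $\mathcal U_J^+$. For $h=\varepsilon^2$ this follows by Picard iteration, since $c_\varepsilon h=h^a$. Otherwise it follows from
$$W_J[\psi]=P_{h/2}w_1+W_{J_2}[\psi+Y_{J,J_2}+P_{\cdot-J_2^-}w_1],\qquad w_1=W_{J_1}[\psi].\tag{4}$$

Let $W^1_J$ be the part of $W_J$ linear in $\lambda$. Its mean is
$$B_J[\psi]=-\lambda\int_J\gamma_\varepsilon(t-J^-)P_{J^+-t}\sin\beta\psi(t)\,dt=O(h^a).$$
With $Y=Y_{J,J_2}$, define the defects
$$D_J[\psi]=W_{J_2}[\psi+Y+P_{\cdot-J_2^-}w_1]-W_{J_2}[\psi+Y],\qquad D^0_J[\psi]=B_{J_2}[\psi+Y]-\mathbb EB_{J_2}[\psi+Y].$$
For $h=\varepsilon^2$, put instead $D_J=W_J-W_J^1$ and $D^0_J=W_J^1-B_J$. On $\mathcal U_J^+$,
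$$\|D_J\|_\infty\le Ch^{2\kappa-\delta}\ \text{ if $J$ is ready},\qquad \|D_J^0\|_\infty\le Ch^a,\qquad \mathbb ED_J^0=0.\tag{5}$$
Iterating (4) gives the exact identities
$$W_I=W_I^1+\sum_h\Sigma_{I,h},\qquad W_I^1=B_I+\sum_h\Sigma^0_{I,h}.\tag{6}$$
Here
$$\Sigma_{I,h}[\psi]=\sum_{J\subset I,\ |J|=h}P_{I^+-J^+}D_J[\psi+Y_{I,J}],$$
and $\Sigma^0$ is defined likewise from $D^0$.

### 2.3 Locality

**Lemma 1.** Suppose $J$ is ready for two noise realizations, possibly with different periods. Let $\psi,\psi'\in\mathcal U_J^+$, with the same $\lambda$. Put
$$\Xi=Z_J+\psi-Z_J'-\psi',\qquad \mathfrak d(x)=\sup_ye^{-|x-y|/(2\sqrt h)}\min(1,|\Xi|_J(y)),$$
where $|\Xi|_J(y)=\infty$ if the derivatives do not exist. Then $|W_J[\psi]-W_J'[\psi']|\le\mathfrak d$, and the same holds for $D_J$.

*Proof.* For $h=\varepsilon^2$, use (2) and the integral equation, whose Lipschitz constant is $Ch^a$.

For the induction step we first improve the bound on each half. Fix $\sigma>0$. We claim that, for phases at distance $ch^\delta$ from the boundary of $\mathcal U_{J_i}$,
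$$|W_{J_i}-W'_{J_i}|(x)\le\sigma\,\mathfrak d_i(x).\tag{7}$$
Here $\mathfrak d_i$ is formed from the difference $\Xi$ of the total phases on $J_i$, but with the weaker rate $1/(2\sqrt h)$.

If $\mathfrak d_i(x)\ge h^{2\delta}$, the claim follows from goodness. Otherwise, add $\chi(|\cdot-x|/(A\sqrt h))\,\Xi$ to the primed phase, where $A$ is a large constant. By Cauchy's estimate, this changes $W'_{J_i}$ by at most $C_Ah^{\kappa-\delta}\mathfrak d_i(x)$.

The total phases now agree on $B(x,A\sqrt h)$. The induction hypothesis has rate $1/\sqrt{2h}$, so it bounds the remaining difference by $Ce^{-A/5}\mathfrak d_i(x)$. Choosing $A$ and then $h_0$ proves (7).

Now $|w_1-w_1'|\le\sigma\mathfrak d$. Since $\mathfrak d(y)\le e^{|x-y|/(2\sqrt h)}\mathfrak d(x)$, (2) gives $|P_\cdot(w_1-w_1')|_{J_2}(x)\le C\sigma\mathfrak d(x)$. Insert this in (4) and in the definition of $D_J$, and apply (7) on $J_2$. Both differences are at most $C\sigma\mathfrak d\le\mathfrak d$. ∎

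### 2.4 Averaging

Summing the defects trivially would cost a factor $|I|/h$. The next lemma reduces this to $(|I|/h)^a$.

**Lemma 2.** Let $h\le|I|$. Outside an event of probability $L^2\exp(-h^{-5\delta})$, uniformly on $\mathcal U_I$,
$$\|\Sigma^0_{I,h}\|_\infty\le h^{a-30\delta},\qquad \|\Sigma_{I,h}\|_\infty\le h^{2\kappa-30\delta}(|I|/h)^a .$$
The second bound is asserted when all $J\subset I$ of length $h$ are ready.

*Proof.* **Step 1: localization.** Put $\rho=h^{1/2-2\delta}$ and
$$\pi_y\psi=\psi(J^+,y)+\chi(|\cdot-y|/\rho)\,\big(\psi-\psi(J^+,y)\big).$$
This is a pointwise convex combination, and each derivative of the cutoff costs $\sqrt s/\rho\le Ch^{2\delta}$. Hence $\|\pi_y\psi\|_J\le(1+Ch^{2\delta})\|\psi\|_J$.

Let $\mathcal A$ be generated by the noise in $J\times B(y,4\rho)$. When $\pi_y\psi\in\mathcal U_J^+$, define
$$\tilde D_{J,y}[\psi]=\frac{\mathbb E[\mathbf 1_{J\text{ ready}}D_J[\pi_y\psi](y)\mid\mathcal A]}{M\,\mathbb P(J\text{ ready}\mid\mathcal A)},$$
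where $M$ is the bound in (5) and $0/0=0$. Set $\tilde D_{J,y}=0$ for other phases.

This functional is bounded by $1$, is holomorphic where $\pi_y\psi\in\mathcal U_J^+$, and is invariant under $\psi\mapsto\psi+2\pi/\beta$. The noise in $J\times B(y,4\rho)$ determines $Z_J$ on $B(y,\rho)$. By Lemma 1, $M\tilde D_{J,y}[\psi]-D_J[\psi](y)$ is therefore negligible whenever $J$ is ready and $\psi$ is within $O(h^{2\delta})$ of $\mathcal U_J$.

Put $\psi^*(t,y+x)=-\psi(t,y-x)$. The equation, the readiness event and the law of the noise are symmetric under this map. Thus $\Phi:=\mathbb E\tilde D_{J,y}$ satisfies
$$\Phi(\psi^*)=-\Phi(\psi).\tag{8}$$

For $D^0$, define $\tilde D$ on the same domain by restricting the spatial integral to $B(y,\rho)$ and dividing by $M=Ch^a$. The same properties hold, and $\Phi=0$.

**Step 2: conditional means.** Fix $\psi\in\mathcal U_I$, and put $X_{J,y}=\tilde D_{J,y}[\psi+Y_{I,J}]$ and $p=h^{-6\delta}$. We claim that for $u\ge I^-$ and $r=J^--u\ge h$,
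$$\|\mathbb E[X_{J,y}\mid\mathcal F_u]\|_{L^p}\le Ch^{-20\delta}(h/r)^b.\tag{9}$$
We may assume $r\ge h^{1-20\delta}$. Write $\psi+Y_{I,J}=\varphi+Y$ with $Y=Y_{u,J}$. The conditional mean is $\mathbb E_Y\Phi(\varphi+Y)$.

Outside an event of probability $\exp(-h^{-7\delta})$, which is negligible in $L^p$, the phase $\pi_y\varphi$ is within $O(h^{2\delta})$ of $\mathcal U_J$, and
$$|\partial^n\varphi|\le Ch^{-6\delta}r^{-|n|/2}\quad\text{on }J\times B(y,1),\qquad n\ne0.\tag{10}$$

Expand $\Phi(\cdot+c)$ in a Fourier series in the real constant $c$. This gives $\Phi=\sum_{q\in\mathbb Z}\Phi_q$ with $\Phi_q(\cdot+c)=e^{iq\beta c}\Phi_q$. Shifting $c$ in the imaginary direction gives $|\Phi_q|\le\exp(-c'|q|h^\delta)$ at all arguments used below. These bounds sum to $Ch^{-\delta}$.

*The neutral term.* Let $\varphi^o=(\varphi+\varphi^*)/2$ and $c_0=\varphi(J^+,y)$. The function $\varphi-\varphi^o-c_0$ is spatially even about $y$ and vanishes at $(J^+,y)$. By (10),
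$$|\pi_y(\varphi-\varphi^o-c_0)|_J\le Ch^{-6\delta}\rho^2/r=Ch^{1-10\delta}/r .$$
Restrict $Y$ to the symmetric event $\|\pi_yY\|_J\le2h^{2\delta}$, at negligible cost. By holomorphy, $\Phi_0$ is also invariant under complex constants within its domain. By (8) and $Y^*\overset{d}=Y$, the restricted expectation of $\Phi_0(\varphi^o+c_0+Y)$ vanishes. Cauchy's estimate gives
$$|\mathbb E_Y\Phi_0(\varphi+Y)|\le Ch^{1-11\delta}/r .$$

*The charged terms.* Put $h'=h^{1-10\delta}$. Write the contribution to $Y(J^+,y)$ of the noise in $[u,J^--h']$ as $\sigma\mathsf N$, with $\mathsf N$ standard normal. Then
$$\sigma^2=\tfrac1{4\pi}\log(r/h')+O(1)\ge1 .$$
Decompose $Y=\mathsf NA+Y^\perp$, where $A=\mathbb E[\mathsf NY]$ and $Y^\perp$ is independent of $\mathsf N$. We have $A(J^+,y)=\sigma$, and (2) gives $\sigma|\partial^nA|\le Ch'^{-|n|/2}$ for $n\ne0$. Thus
$$|\pi_y(A-\sigma)|_J\le C\rho/\sqrt{h'}=Ch^{3\delta}.$$

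At negligible cost, restrict the expectation of the bounded function $\Phi-\Phi_0$ to $|\mathsf N|\le h^{-\delta}$ and $\|\pi_yY^\perp\|_J\le Ch^{2\delta}$. Given $Y^\perp$, the $q$-th term is
$$\int_{-h^{-\delta}}^{h^{-\delta}}e^{iq\beta\sigma z-z^2/2}\,\Phi_q\big(\varphi+Y^\perp+z(A-\sigma)\big)\frac{dz}{\sqrt{2\pi}} .$$
The last factor is holomorphic, with the stated bound, for $|z|\le2h^{-\delta}$. Shift the contour by $i\beta\sigma\operatorname{sgn}q$. The vertical sides are negligible, and the horizontal side gains
$$e^{\beta^2\sigma^2(1/2-|q|)}\le C(h'/r)^b.$$
Summing over $q\ne0$ proves (9).

**Step 3: martingale summation.** Split $I$ into an initial interval of length $h$, which we bound trivially, and the intervals $I'=I^-+[S,2S]$ with $S=h,2h,\dots,|I|/2$. Since $P_t$ is a contraction, it suffices to estimate
$$\Theta(\psi,x)=\sum_{J\subset I'}\int p_{I'^+-J^+}(x-y)X_{J,y}\,dy .$$
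We omit the last $J$, which contributes at most $1$. We also restrict to $|x-y|\le\sqrt S\,h^{-2\delta}$, at negligible cost.

For dyadic $r\in[h,S]$, let $u_r=r(\lfloor J^-/r\rfloor-1)$, and put $u_{h/2}=J^+$. Since $u_S=I^-$,
$$X_{J,y}=\mathbb EX_{J,y}+\sum_rd^r_{J,y},\qquad d^r_{J,y}=\mathbb E[X_{J,y}\mid\mathcal F_{u_{r/2}}]-\mathbb E[X_{J,y}\mid\mathcal F_{u_r}].$$
By (9), $\|d^r_{J,y}\|_{L^p}\le Ch^{-20\delta}(h/r)^b$. Given $\mathcal F_{u_r}$, this variable is centred and depends only on the noise in $[u_r,u_r+2r]\times B(y,Cr^{1/2-2\delta})$.

Partition the product of $I'$ and the torus into boxes of duration $r$ and side comparable to $r^{1/2-2\delta}$. Group the pairs $(J,y)$ accordingly. Colour the boxes with a bounded number of colours, so that boxes of one colour have disjoint noise regions and their distinct time slabs are not adjacent. Within each colour, the box sums, ordered by time and then arbitrarily, are martingale differences.

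Let $\omega$ denote the total heat-kernel weight of a box. Each time slab has total weight at most $r/h$. In the $j$-th slab from the end, $\omega\le Ch^{-4\delta}r/(hj)$. Hence
$$\sum\omega^2\le Ch^{-4\delta}(r/h)^2\log(1/h).$$
Apply Burkholder's inequality $\|\sum d_i\|_p\le Cp(\sum\|d_i\|_p^2)^{1/2}$, sum over $r$, and use (9) for the means. This gives
$$\|\Theta(\psi,x)\|_{L^p}\le Ch^{-28\delta}\sqrt{\log(1/h)}\,(S/h)^a.\tag{11}$$
For $D^0$, only $r=h$ contributes, so the last factor is absent. The probability of exceeding $e$ times the bound (11) is at most $e^{-p}$.

**Step 4: uniformity in the phase.** Fix $x$. Then $\Theta$ depends on $\psi$ only in $I'\times B(x,C\sqrt S\,h^{-2\delta})$. Rescale this region parabolically by $\sqrt S$, and subtract a multiple of $2\pi/\beta$ from $\psi$. Its $C^k$ norm is then at most $Ch^{-8\delta}$.

On cubes of side $h^{2/k}$, Taylor's formula (Newton's formula in the lattice variables) approximates $\psi$ by polynomials to within $o(h)$. There are $Ch^{-4\delta-6/k}$ cubes. Rounding the coefficients gives an $h$-net for $(\psi,\lambda)$ in the supremum norm on this region, with centres in $\mathcal U_I$ and at most $\exp(h^{-5\delta})$ elements.

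Suppose $\psi,\psi'\in\mathcal U_I$ are $h$-close there. Then
$$|\pi_y(\psi-\psi')|_J\le Ch^{1-6\delta}/S .$$
For $|n|\ge2$ this follows from their smoothness at scale $S$, and for $|n|=1$ by interpolation. When (3) holds for all $Y_{I,J}$, Cauchy's estimate therefore gives $|\Theta(\psi,x)-\Theta(\psi',x)|\le Ch^{-7\delta}$.

Before the spatial restriction, $\Theta$ is $Ch^{-3/2}$-Lipschitz in $x$. So it suffices to consider $CL^2h^{-4}$ points in one period. A union bound using $e^{-p}=\exp(-h^{-6\delta})$, followed by summation over $S$ and multiplication by $M$, proves the lemma. ∎

### 2.5 Stability and the continuum limit

Let $\mathcal E(L,h)$ be the event that $\|\eta\|_{C^{2k}([0,T]\times\mathbb R^2)}\le h^{-\delta}$ and that, for all $J\subset I\subset[0,T]$ with $|I|\le h$, the bounds of Lemma 2 hold and (3) holds everywhere for $Y_J$ and $Y_{I,J}$. Then
$$\mathbb P(\mathcal E(L,h)^c)\le C_TL^2\exp(-h^{-\delta}).\tag{12}$$
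On this event **every such interval is good**. Indeed, by induction on the length, (6) and Lemma 2 give
$$\|W_I-W_I^1\|_\infty\le C|I|^{3a/2},\qquad \|W_I\|_\infty\le C|I|^{a-30\delta}\le|I|^\kappa.\tag{13}$$

From now on we allow a deterministic real phase $\vartheta(t,x)$ in (1), replacing $\sin\beta\phi$ by $\sin\beta(\phi+\vartheta)$. We call it *admissible* if its derivatives of orders $1,\dots,k$ are bounded by a fixed constant. The function itself need not be bounded. Then $v=\phi-Z$ solves
$$\mathcal Lv=-\lambda c_\varepsilon\sin\beta(Z+\vartheta+v)+\eta .$$

On $J$, let $u$ solve $\mathcal Lu=\eta$ with $u(J^-)=v(J^-)$. Then
$$v(J^+)=u(J^+)+V_J(v(J^-)),\qquad V_J:=W_J[Y_J+\vartheta+u].$$
On $\mathcal E(L,h)$, if $|J|\le h$ and $\|\vartheta+u\|_J\le1$, then
$$\|v(t)-u(t)\|_\infty\le C(t-J^-)^\kappa,\qquad t\in J.\tag{14}$$
To see this, split $[J^-,t]$ into dyadic intervals of decreasing lengths and a remainder shorter than $\varepsilon^2$, and apply (13) successively.

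For intervals shorter than $\varepsilon^2$ we have $c_\varepsilon|J|\le|J|^a$. On them, (14) and the weighted Lipschitz bound used in §3 hold for all real phases by Gronwall's inequality.

Let $\mathsf R$ be the rotation with cosine $3/5$ and sine $4/5$. Since $5$ divides $L$, the periods of $\zeta^L$ also belong to the rotated lattice $\mathsf R\varepsilon\mathbb Z^2$.

**Lemma 3.** Fix $L,h$ and $|J|\le h$, and let the phases $\vartheta$ converge uniformly. On the intersection of the events $\mathcal E(L,h)$ for spacings $\varepsilon$ and $\varepsilon'$,
$$\sup_{v\text{ real},\ \|v\|_\infty\le|J|^{-5\delta}}\|V_J^\varepsilon(v)-V_J^{\varepsilon'}(v)\|_\infty\to0$$
in probability as $\varepsilon,\varepsilon'\to0$. This remains true if one lattice is rotated by $\mathsf R$.

*Proof.* The maps are uniformly bounded for $|\lambda|\le3\lambda_0/2$. It therefore suffices to treat each Taylor coefficient $V_J^{(n)}$ in $\lambda$. We argue by induction on $n$, for all $J$, on the complex sets
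$$\|\operatorname{Re}v\|_\infty\le|J|^{-5\delta}+c/n,\qquad \|\operatorname{Im}v\|_\infty\le c/n,$$
where $c$ is a small constant.

By Lemma 2 and Cauchy's estimate, the scales below $h_1$ in (6) contribute $O(h_1^{a/2})$, uniformly in $\varepsilon$. Finitely many terms remain.

For $n=1$ they are built from $P_t$ and the explicit functionals $B_{J'}$. These converge by §2.1 and dominated convergence. For $n\ge2$ each defect has the form
$$V_{J_2'}\big(u(J_2'^-)+V_{J_1'}(u(J'^-))\big)-V_{J_2'}\big(u(J_2'^-)\big).$$
Since $V$ vanishes at $\lambda=0$, the $n$-th coefficient involves only coefficients of lower order and their derivatives in $v$. These converge by induction and Cauchy's estimate. None of the limits depends on the orientation of the lattice. ∎

## 3. Infinite volume

Fix $\theta\in(0,\delta]$ and allow $L=\infty$. For $R\in\mathcal N$, let $v^R$ be the solution with noise $\zeta^{L\wedge R}$, initial value $v_0^R=\chi(|\cdot|/R)v_0$, and phase
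$$\vartheta(t,0)+\chi(|\cdot|/R)(\vartheta-\vartheta(t,0)).$$
Choose a dyadic $h_R\simeq R^{-\theta}$. Call $R$ **tame** if $\mathcal E(L\wedge R,h_R)$ holds and either
$$\text{(i)}\ \ \|v_0^R\|_\infty\le2R^\theta\qquad\text{or}\qquad\text{(ii)}\ \ \|v_0^R\|_{C^{-\theta}}\le R^{\delta\theta}.$$
By (12), the noise condition holds for all $R\ge r^*$, where $\mathbb P(r^*>r)\le Ce^{-r^c}$. Condition (ii) holds for all large $R$, uniformly on bounded subsets of $\mathcal X$. The estimates below are pathwise, so $v_0$ may depend on the noise.

**Lemma 4.** If $R$ is large and tame, then $\|v_t^R-P_tv_0^R\|_\infty\le CR^\theta$ for $t\le T$. In case (i),
$$\|v^R_t\|_\infty\le e^{-m^2t}\|v_0^R\|_\infty+CR^{\theta(1-\kappa)}.\tag{15}$$
If all $R'\ge R$ are tame, then
$$|v-v^R|\le CR^{-\kappa/2}\quad\text{on }[0,T]\times B_{R/4}.\tag{16}$$

*Proof.* The lattice equation obeys the comparison principle. On each interval of length $h=h_R$, compare $v^R$ with the solutions started from the constants $\pm\|v^R(J^-)\|_\infty$.

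As long as these constants are $O(1/h)$, their free evolutions satisfy $\|\vartheta+u\|_J\le1$, because the seminorm ignores real constants. By (14), each step multiplies the bound by $e^{-m^2h}$ and adds at most $Ch^\kappa$. This proves (15).

In case (ii), the bound $|\partial^nP_tv_0^R|\le CR^{\delta\theta}s^{-\theta/2-|n|/2}$ lets us apply (14) directly on $[0,h]$. It gives $\|v_t^R\|_\infty\le R^\theta$ for $R^{-1}\le t\le h$. We then continue as in case (i).

To compare $v^R$ and $v^{2R}$, use steps of length $h'\simeq R^{-1/2}$. Both phases lie in $\mathcal U_J$, since $h'^{6\delta}R^\theta\to0$. Put
$$e_j=\sup_xe^{-|x|}|v^R-v^{2R}|(jh',x)\quad(j\ge1),\qquad e_0=0 .$$
The initial data and the fields $Z,\eta,\vartheta$ agree on $B_{R-5}$. Lemma 1 and (2) give
$$e_{j+1}\le C(e_j+Re^{-R}).$$
There are $O(\sqrt R)$ steps, so $e_j\le e^{-R/2}$. By (14), $|v^R-v^{2R}|\le CR^{-\kappa/2}$ on $B_{R/4}$ at all times.

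For fixed $\varepsilon$ the drift is Lipschitz, so $v^R\to v$ pointwise as $R\to\infty$. Summing over $R'\ge R$ proves (16). ∎

**Proof of Theorem A.** We prove a little more: the initial data may converge in $\mathcal X$, and the admissible phases may converge locally uniformly.

Fix $R$, and choose $h$ so small that, with high probability, $\mathcal E(R,h)$ holds and $\|v_t^R\|_\infty\le(t\wedge h)^{-5\delta}$. At a much smaller dyadic time $t$, (14) shows that $v_t^R$ is within $Ct^\kappa$ of its free evolution, which converges.

Propagate through $[t,2t],[2t,4t],\dots,[h/2,h]$, and then through steps of length $h$. Each step converges by Lemma 3 and has Lipschitz constant $1+C|J|^{\kappa-\delta}$. The product of these constants is bounded independently of $t$. Letting $t\to0$ shows that $v^R$ is Cauchy in probability at dyadic times. By (14), $v^R-P_\cdot v_0^R$ converges uniformly on $[0,T]$.

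Lemma 4 now shows that $v-P_\cdot v_0$ converges locally uniformly. It also shows that this function is $O(\langle x\rangle^\theta)$, uniformly in probability, for every $\theta>0$. Thus $\phi=Z+v$ converges in $C([0,T],\mathcal X)$.

Because we allowed converging data, the limit is continuous in probability in $\phi_0$. The Markov property and order preservation pass to the limit. ∎

The limiting dynamics is covariant under dyadic translations and coordinate reflections. By Lemma 3 it is also covariant under $\mathsf R$. These maps generate a dense subgroup of the Euclidean group.

**Lemma 5.** Let $m>0$ and let $\theta>0$ be small. There are $C,c>0$ such that, for every bounded $\mathcal K\subset\mathcal X$,
$$\limsup_{n\to\infty}\ \sup\ \mathbb P\big(\|v_n\|_{L^\infty(B_R)}>R^\theta\text{ for some }R\in\mathcal N,\ R\ge r\big)\le Ce^{-r^c}.\tag{17}$$
The supremum is over $\phi_0\in\mathcal K$, admissible phases and all regularizations, including the limit. The corresponding laws of $\phi_t$, $t\ge0$, are tight.

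*Proof.* Let $r_n$ be the least radius beyond which $\|v_n\|_{L^\infty(B_R)}\le R^\theta$. Let $r_n^*$ be the noise radius for $[n,n+1]$, increased by a large constant. If $R\ge\max(r_n/2,r_n^*)$, Lemma 4 applied at $4R$ gives
$$\|v_{n+1}\|_{L^\infty(B_R)}\le e^{-m^2}(8R)^\theta+CR^{\theta(1-\kappa)}\le R^\theta,$$
provided $8^\theta e^{-m^2}<1$. Hence
$$r_n\le\max\Big(2^{1-n}r_1,\ \max_{1\le j<n}2^{j+1-n}r_j^*\Big).$$
The variable $r_1$ is uniformly tight, by Lemma 4 with $\theta/2$. A union bound gives (17) and tightness at integer times. Lemma 4 covers the intermediate times. ∎

## 4. Proof of Theorem B

Let $G$ be a periodic, time-independent admissible phase, and put $g=(m^2-\Delta_\varepsilon)G$. If $\phi$ solves the equation with phase $G$, then $G+\phi$ solves (1) with the additional force $g$. The reversible measure of the latter equation is
$$\mu^g_{\varepsilon,L}\propto e^{\phi(g)}\mu_{\varepsilon,L}.$$
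Let $\nu^G_{\varepsilon,L}$ be the corresponding law of the field minus $G$.

By Lemma 5, these laws satisfy the tail bounds of Theorem B uniformly, and so are tight. By the proof of Theorem A, their limit points are reversible for the limiting dynamics.

Below, $\Psi$ denotes a bounded increasing Lipschitz function of finitely many $\phi(f_i)$, with $0\le f_i\in C_c^\infty$. Such functions determine measures, and their span is dense in $L^2$ of any probability measure on $\mathcal X$.

### 4.1 The largest invariant measure

Let $G=\tau\langle x/r_0\rangle$, with $\tau>0$ small and $r_0$ so large that $(m^2-\Delta_\varepsilon)G\ge0$. Approximate $G$ by periodizing $\chi(4|x|/L)G$. Let $\nu^G$ be a limit point of the resulting measures. We claim that, for every $\phi_0\in\mathcal X$,
$$\limsup_{t\to\infty}\mathsf T_t\Psi(\phi_0)\le\int\Psi(G+\phi')\,\nu^G(d\phi').\tag{18}$$

Let $\phi$ evolve with phase $0$ and $\phi'$ with phase $G$. With common noise, the relation $\phi\le G+\phi'$ is preserved. An *ordered subcoupling* of two laws is a measure concentrated on this relation whose marginals are bounded above by those laws.

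We first show that, for each bounded $\mathcal K$, there are $n$ and $c_{\mathcal K}>0$ such that any two initial conditions in $\mathcal K$ admit an ordered subcoupling of mass $c_{\mathcal K}$ at time $n$.

By (17), there is $A$ with the following property. For all large $n$ and any admissible phases, two solutions with common noise and data in $\mathcal K$ differ at time $n$ by at most $A\langle x\rangle^{1/2}$, with probability at least $1/2$.

Choose $H_0\in C_c^\infty$, with derivatives of orders $1,\dots,k$ bounded by $1$, such that $G+H_0\ge A\langle x\rangle^{1/2}$. Take $n\ge\|H_0\|_\infty$ large and put $H=(t/n)H_0$. The phase $G+H$ is admissible on $[0,n]$. If $\phi''$ has this phase and starts from $\phi_0'$, the event
$$E=\{\phi_n\le G+H_0+\phi_n''\}$$
has probability at least $1/2$.

The process $H+\phi''$ solves the equation with phase $G$ and the additional square-integrable force $\mathcal LH$. By the Cameron–Martin theorem, it has the law of $\phi'$ under $\varrho\,\mathbb P$, for a lognormal density $\varrho$ that does not depend on the data. This identity passes from the lattice to the limit. The image of $\min(1,\varrho)\mathbf 1_E\,\mathbb P$ under $(\phi_n,H_0+\phi_n'')$ is the required subcoupling.

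Now fix $\sigma>0$. By tightness, choose $\mathcal K$ of mass at least $1-\sigma/2$ under $\nu^G$ and under every $\mathsf T_t(\phi_0,\cdot)$. Suppose an ordered subcoupling of these two laws has mass at most $1-\sigma$. Both uncoupled remainders then give mass at least $\sigma/2$ to $\mathcal K$.

Evolve the coupled part with common noise, and apply the preceding construction to these portions of the remainders. After time $n$, the ordered mass has increased by $c_{\mathcal K}\sigma/2$. After finitely many repetitions it exceeds $1-\sigma$, and it remains so at later times. This proves (18).

Let $\mu$ be a limit point of $\nu^G$ as $\tau\to0$. By a diagonal argument,
$$\mu=\lim_j\nu^{G_j}_{\varepsilon_j,L_j},\qquad G_j\to0\text{ locally, together with its derivatives}.\tag{19}$$
Thus $\mu$ is reversible for $\mathsf T_t$ and has the stated tails. By (18),
$$\limsup_{t\to\infty}\mathsf T_t\Psi(\phi_0)\le\mu(\Psi)\qquad\text{for all }\phi_0\in\mathcal X.\tag{20}$$
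Fatou's lemma shows that $\mu$ dominates every invariant probability measure.

### 4.2 The axioms

A largest invariant measure is unique. So $\mu$ inherits the dense group of symmetries of the dynamics, and by continuity it is Euclidean invariant.

The measures $\mu^{g_j}_{\varepsilon_j,L_j}$ have nearest-neighbour ferromagnetic interactions and reflection-symmetric single-site potentials. They are reflection positive, and hence so is $\mu$.

The tail bound gives $|\mu(\prod_{i\le n}\phi(f_i))|\le(n!)^C\prod_i\|f_i\|$ for a suitable Schwartz norm. This is the growth condition of [OS].

For mixing, (20) and $\mu(\mathsf T_n\Psi)=\mu(\Psi)$ imply $\mathsf T_n\Psi\to\mu(\Psi)$ in $L^1(\mu)$. Start the process from $\mu$. By (16), $\Psi(\phi_n)$ is approximated in $L^2$ by functions of $\phi_0$ and of the noise in a bounded spatial region.

The same holds for a translate $\Psi'_x$ of a second observable, with an error independent of $x\in\mathbb Z^2$. For large $|x|$, the two approximations are conditionally independent given $\phi_0$. Hence
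$$\limsup_{|x|\to\infty}|\operatorname{Cov}_\mu(\Psi,\Psi_x')|\le C\|\mathsf T_n\Psi-\mu(\Psi)\|_{L^1(\mu)}\xrightarrow[n\to\infty]{}0 .$$
Continuity of translations extends this to $x\in\mathbb R^2$. Density extends it to all of $L^2(\mu)$, which gives the cluster axiom.

### 4.3 Non-Gaussianity

Suppose $\lambda\ne0$ and $\mu$ is Gaussian. Start from $\phi_0\sim\mu$, independently of the noise. By (17) and a weak limit, $\mu$ is the law of $Z_0+v$, where $\|\langle x\rangle^{-\theta}v\|_\infty$ has all moments. We estimate variances using this representation and the triangle inequality in $L^2$.

Let $h\to0$ dyadically, and put $X'=(P_h\phi_h)(0)$. This variable is Gaussian by stationarity. Take $R\simeq h^{-4/\kappa}$, and take $\varepsilon$ sufficiently small depending on $h$. Let $\bar\phi$ be the $R$-localized lattice field evolved with $\lambda=0$. It is Gaussian. Put $X=(P_h\bar\phi_h)(0)$ and $w=X'-X$.

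By (12), (13), (16), the tails of $\mu$ and Theorem A, outside an event of probability $O(h^{100})$,
$$|w|\le Ch^\kappa,\qquad w=w_1+O(h^{3a/2}),$$
where
$$w_1=-\lambda c_\varepsilon\int_0^h\!\!\int p_{2h-t}(y)\sin\beta\bar\phi_t(y)\,dy\,dt .$$

The exceptional event can be ignored in the expectations below. Indeed, $w$ has logarithmically bounded moments. Also $\mathbb Ew_1^2\le Ch^{-2}$, because the noise after time zero gives the locally integrable bound
$$c_\varepsilon^2\big|\mathbb Ee^{i\beta(\bar\phi_t(y)\pm\bar\phi_{t'}(y'))}\big|\le C(tt')^{-b}+C(|t-t'|+|y-y'|^2)^{-2b},$$
with distance measured on the torus. Therefore
$$\mathbb Ee^{i\beta X'}-\mathbb Ee^{i\beta X}=i\beta\,\mathbb E[e^{i\beta X}w_1]+O(h^{3a/2}).\tag{21}$$

Both $X$ and $X'$ have variance $(1+o(1))\log(1/h)/4\pi$. Their means and standard deviations differ by at most $\|w\|_{L^2}\le Ch^\kappa$. The left side of (21) is thus at most $h^{b+\kappa-o(1)}=o(h^a)$ in modulus.

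For the right side, put $Q_\pm=c_\varepsilon\mathbb Ee^{i\beta(X\pm\bar\phi_t(y))}$. Then
$$\mathbb E[e^{i\beta X}w_1]=\frac\lambda{2i}\int_0^h\!\!\int p_{2h-t}(y)(Q_--Q_+)\,dy\,dt .$$
The noise after time zero gives $|Q_\pm|\le Ct^{-b}$, so the region $|y|>1$ is negligible. For $|y|\le1$ we have the following.

- The covariance of $Z$ is nonnegative, so the initial data contribute at least $(1-o(1))\log(1/h)/4\pi$ to $\operatorname{Var}(X+\bar\phi_t(y))$. Thus $|Q_+|\le t^{-b}h^{b-o(1)}$.
- The mean of $\mu$ is constant, so $\arg Q_-=o(1)$.
- If $t\ge h/2$ and $|y|\le\sqrt h$, then $\operatorname{Var}(X-\bar\phi_t(y))\le\log(h/\varepsilon^2)/4\pi+C$. Thus $|Q_-|\ge ch^{-b}$ there.

It follows that $|\mathbb E[e^{i\beta X}w_1]|\ge ch^a$. This contradicts (21), and part 1 is proved.

### 4.4 Uniqueness for $\lambda\ge0$

We first recall Gaussian domination [FP]. With $\mathsf C=(m^2-\Delta_\varepsilon)^{-1}$, a Gaussian shift gives
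$$\mu_{\varepsilon,L}(e^{\phi(g)})=e^{(g,\mathsf Cg)/2}\,\frac{\mathcal Z(\mathsf Cg)}{\mathcal Z(0)},\qquad \mathcal Z(G)=\mathbb E_{\rm GFF}\exp\Big(\frac{\lambda c_\varepsilon}\beta\int\cos\beta(\phi+G)\Big).$$
Expand the exponential and write the cosines as complex exponentials. Each term is a nonnegative Gaussian weight times a phase depending on $G$. Thus $\mathcal Z(G)\le\mathcal Z(0)$. Together with Jensen's inequality and evenness, this gives
$$1\le\mu_{\varepsilon,L}(e^{\phi(g)})\le\exp(\|g\|_2^2/2m^2).$$
By Jensen's inequality again, $t\,\mu^g_{\varepsilon,L}(\phi(f))\le\|g+tf\|_2^2/2m^2$. Taking $t=\|g\|_2/\|f\|_2$ yields
$$\mu^g_{\varepsilon,L}(\phi(f))\le2m^{-2}\|g\|_2\|f\|_2.\tag{22}$$

For large $\ell$, let
$$\tilde G(x)=\ell^{1/10}\operatorname{sech}\big((\langle x\rangle-\ell)/\ell^{1/5}\big),$$
cut off and periodized as before. This phase is admissible. Its force $\tilde g$ satisfies $\|\tilde g\|_2\le C\ell^{7/10}$. Along the sequence (19), we have $\tilde g\ge m^2\tilde G/2\ge g_j$ on $B_\ell$ for large $j$.

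Run the two stationary lattice dynamics with common noise for a long time. By (17), this couples $\nu^{G_j}_{\varepsilon_j,L_j}$ and $\nu^{\tilde G}_{\varepsilon_j,L_j}$ so that the fields differ by at most $C\ell^{\delta}$ on $B_{\ell+1}$, except with probability $Ce^{-\ell^c}$.

On the outer lattice boundary of $B_\ell$, we have $\tilde G-G_j\ge\ell^{1/10}/3$. So the full fields, with laws $\mu^{g_j}_{\varepsilon_j,L_j}$ and $\mu^{\tilde g}_{\varepsilon_j,L_j}$, have ordered boundary values outside the same event.

Take $f\ge0$ supported in $B_{1/2}$ with integral $1$, and put $f_\ell=\ell^{-2}f(\cdot/\ell)$. By the spatial Markov property and ferromagnetic monotonicity, the conditional mean of $\phi(f_\ell)$ increases with the boundary values and with the force inside $B_\ell$.

On the exceptional event we use Cauchy–Schwarz, since the second moments are at most polynomial in $\ell$, uniformly in $j$. With (22), this gives
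$$\mu(\phi(f_\ell))\le C\ell^{7/10}\ell^{-1}+o(1)\xrightarrow[\ell\to\infty]{}0 .$$
The constant mean of $\mu$ is therefore nonpositive.

The equation is odd, so the law $\mu^-$ of $-\phi$ under $\mu$ is the smallest invariant measure. For each $\Psi$, the function $C\sum_i\phi(f_i)-\Psi$ is increasing when $C$ is large. Hence
$$0\le\mu(\Psi)-\mu^-(\Psi)\le2C\sum_i\mu(\phi(f_i))\le0 .$$
Thus $\mu=\mu^-$, which proves uniqueness.

Inequality (20), its reflection under $\phi\mapsto-\phi$, and tightness give $\mathsf T_t(\phi_0,\cdot)\to\mu$. Every limit point of $\mu_{\varepsilon,L}$ is invariant and so equals $\mu$. ∎

## 5. Proof of Theorem C

In this section $\mathcal L=\partial_t-\Delta$, with heat kernel $p$. Let $\mathcal P$ be the lift of heat convolution, $\mathcal R$ the reconstruction operator, and $Pu_0$ the polynomial lift of the heat flow. A solution satisfies
$$U=Pu_0+\mathcal P\Big(\mathbf 1_{t>0}\sum_iF_i(U)\Xi_i\Big).$$

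On an interval $(s,s+h]$ with $h\le1$, take the norms relative to the initial time $s$ and integrate from $s$. For function-like modelled distributions, the local theory gives
$$\|Pu_0\|_x\lesssim\sup_ye^{-2|x-y|}|u_0(y)|,\qquad \|\mathcal P(V\Xi_i)\|_x\lesssim h^{\alpha/4}\sup_ye^{-2|x-y|}N(y)^C\|V\|_y,$$
$$\|VV'\|_x\lesssim N(x)^C\|V\|_x\|V'\|_x,\qquad \|F(V)\|_x\lesssim N(x)^C(1+\|V\|_x)^C.\tag{23}$$
These are the local estimates of [H, Propositions 6.12, 6.13, 6.16, Theorem 7.1, Lemmas 7.3, 7.5]. The smooth part of the heat kernel is summed over unit balls using its Gaussian decay. The polynomial dependence is recorded in [ES, §2 and Appendix A]. The last constant depends on $F$ only through a $C_b^n$ norm.

Put $\chi_R=\chi(|\cdot|/R)$ and $N_R=\sup_{B_{3R}}N$. We first replace $F_i$ by $\chi_RF_i$ and take bounded initial data. By (23), the local existence time is bounded below by an inverse polynomial in $N_R$ and $1+\|u_0\|_\infty$.

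**Step 1: comparison for an arbitrary admissible model.** Let $U,U'$ solve the cut-off equation, with $u(s)\le u'(s)$. Their difference $V=U'-U$ solves a linear equation with the compactly supported coefficients
$$A_i=\chi_R\int_0^1F_i'(U+\sigma V)\,d\sigma .$$
On a short interval, solve
$$H=P\langle\cdot\rangle+(t-s)\mathbf 1+\mathcal P\Big(\sum_iA_iH\Xi_i\Big).$$
By (23), we may arrange $\mathcal RH\ge\langle x\rangle/2$. The function $\mathcal RV$ is bounded and at least $-C(t-s)^{\alpha/4}$.

Suppose $\mathcal RV$ is negative somewhere. Then $\varsigma=\sup(-\mathcal RV/\mathcal RH)>0$ is attained at some $z_0=(t_0,x_0)$ with $t_0>s$. Put $Q=V+\varsigma H$ and $q=\mathcal RQ$. Then
$$q\ge0,\qquad q(z_0)=0,\qquad \mathcal Lq=\varsigma+\mathcal R\sum_iA_iQ\Xi_i .$$

We claim that the whole jet $Q(z_0)$ vanishes. Modulo polynomials it equals $\sum_i\mathcal I(A_iQ\Xi_i)(z_0)$, and this operation raises degrees by at least $\alpha$. So the lowest nonzero component of $Q(z_0)$ would be a polynomial.

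That polynomial is not constant, since $q(z_0)=0$. If it were linear, we would have $q(t_0,x_0+x)=\ell\cdot x+o(|x|)$ with $\ell\ne0$, contradicting $q\ge0$. As $\gamma<2$, the claim follows.

The reconstruction theorem now bounds $\mathcal Lq-\varsigma$ by $C\rho^{\gamma+\alpha-2}$ on test functions at scale $\rho$ about $z_0$. This extends to test functions with Gaussian tails by summing over annuli.

Test against $\chi((t_0-t)/r^2)\,p_{t_0-t}(x_0-x)$, decomposed into dyadic time scales. The term containing the derivative of $\chi$ has a favourable sign because $q\ge0$. Hence
$$0=q(z_0)\ge\varsigma r^2-Cr^{\gamma+\alpha}.$$
This is impossible for small $r$, since $\gamma+\alpha>2$. Iterating over short intervals proves $u\le u'$ on the common interval of existence.

**Step 2: polynomial bounds.** We use the barriers of [ES]. If $u$ starts from a constant $c$, then $u-c$ starts from zero with nonlinearities $F_i(c+\cdot)$. Their norms do not depend on $c$. Thus $|u-c|\le1$ for a time $(CN_R)^{-C}$, uniformly in $c$.

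By Step 1, every cut-off solution satisfies
$$\|u(t)\|_\infty\le\|u_0\|_\infty+C_TN_R^C,$$
and so exists on $[0,T]$. Let $U^R$ be the solution with data $\chi_Ru_0$. Applying (23) on polynomially many overlapping short intervals gives
$$\sup_x\|U^R\|_x\lesssim R^{C_0\theta},\tag{24}$$
where $C_0\ge1$ does not depend on $\theta$.

**Step 3: removing the cutoff.** Suppose $U,U'$ solve equations whose cutoffs equal $1$ on $B_R$, allowing also no cutoff. Suppose their initial data agree on $B_R$. Suppose also that the data, $N(x)$, $\|U\|_x$ and $\|U'\|_x$ are all $O((R+|x|)^{\theta_1})$.

Split the difference of the nonlinearities using $\chi_{R/2}$. The inner part is linear in $U-U'$, with coefficients of size $R^{C\theta_1}$. The outer part is polynomially bounded and vanishes on $B_{R/2}$. On $(s,s+h]$, (23) shows that $e=\sup_xe^{-|x|}\|U-U'\|_x$ satisfies
$$e\le C\sup_xe^{-|x|}|u-u'|(s,x)+Ch^{\alpha/4}R^{C\theta_1}e+Ce^{-R/3}.$$

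Take $h\simeq R^{-1/2}$, and fix $\theta_1$ so small that the middle term can be absorbed for large $R$. Iterating over $O(\sqrt R)$ overlapping intervals gives, on all of $[0,T]$,
$$\|U-U'\|_x\le e^{|x|-R/4}.\tag{25}$$

Set $\theta_0=\theta_1/C_0$. By (24) and (25), $U^R$ converges locally as $R\to\infty$ dyadically, and $\|U^R\|_x\lesssim\langle x\rangle^{C_0\theta}$ uniformly in $R$. By (23), the limit solves the equation. For two solutions in the uniqueness class, (25) applies with arbitrarily large $R$, so they coincide. ∎
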